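\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Res}{Res}
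\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\textbf{Absence of continuous branches of standing gravity waves\\ for almost every depth}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two-dimensional standing gravity waves on a layer of finite depth and ask whether those of small amplitude form a continuous family. Because of small divisors, the existence theory only gives Cantor-like families, and it has remained open whether the gaps belong to the problem or to the method. We prove that, for almost every depth, no continuous branch of smooth standing waves bifurcates from the fundamental mode. More precisely, in any bounded set of sufficiently smooth non-flat solutions, the bifurcation point has arbitrarily small neighbourhoods which are both open and closed. No regularity in a parameter is assumed, and branches are allowed to fold. The obstruction is the critical value of a bifurcation equation attached to a high resonant harmonic. We show by reduction modulo primes that its leading coefficient does not vanish, and we carry this information to typical depths by analytic continuation.
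\end{abstract}

\section{Introduction}\label{sec:1}

Near an elliptic equilibrium of a finite-dimensional Hamiltonian system, each non-resonant normal mode continues to a curve of periodic solutions. For a system with infinitely many degrees of freedom the situation is different. The frequency of the motion changes with the amplitude, and its multiples run into the frequencies of higher modes at a dense set of amplitudes. One can still construct periodic solutions by removing a small interval around each resonance, but the construction says nothing about the removed intervals. The solutions might lie on a curve after all.

The classical instance of this problem is that of standing water waves. Consider a two-dimensional irrotational perfect fluid of mean depth $h$, subject to gravity, with no surface tension. We rescale the wavelength and the time period to $2\pi$, so that the dimensionless gravity $g$ becomes an unknown, proportional to the square of the physical period. The elevation $\eta(x,t)>-h$ of the surface and the trace $\psi(x,t)$ of the velocity potential satisfy
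\begin{equation}\label{eq:ww}
\eta_t-G(\eta)\psi=0,\qquad
\psi_t+g\eta+\frac12\psi_x^2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}-\beta=0 ,
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator of the layer and $\beta$ is a constant. A \emph{standing wave} is a real solution $(\eta,\psi,g)$ on $\TT^2=(\RR/2\pi\ZZ)^2$ such that $\eta$ has zero average and the pair $(\eta,\psi)$ is \emph{symmetric}. By this we mean that both functions are even in $x$, the first is even in $t$ and the second is odd in $t$.

The flat state $\eta=\psi=0$ solves \eqref{eq:ww} for every $g$. If $g$ equals $\gamma:=\coth h$, the linearised equations have the solution
\begin{equation}\label{eq:mode}
\eta=\e\cos x\cos t,\qquad \psi=-\e\gamma\cos x\sin t ,
\end{equation}
which is the fundamental mode. The other harmonics carry the divisors $j\tanh jh-n^2\tanh h$, with $j,n$ integers, and these accumulate at zero. Hence the theorems which produce a curve \cite{CR} or a continuum \cite{Ra} of bifurcating solutions do not apply, and the known existence proofs \cite{PT,IPT} rely on the Nash--Moser method.

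Wilkening and Yu \cite[Section 1]{WY} ask whether the resonances really destroy the smooth dependence of standing waves on the amplitude, or whether the Cantor sets are an artefact of that method. We shall see that, for almost every depth, the resonances destroy even the continuity of the family.

\section{Main result}\label{sec:2}

Let $O_h:=(0,0,\coth h)$ be the bifurcation point. Given an integer $s$ and $R>0$, let $\Sigma_R(h)$ be the set formed by $O_h$ and by all standing waves of depth $h$ with
\[
0<\|(\eta,\psi)\|_{C^s(\TT^2)}\le R .
\]
We give $\Sigma_R(h)$ the topology of $L^2\times L^2\times\RR$. By interpolation it is also the topology of $C^{s-1}\times C^{s-1}\times\RR$.

\begin{thm}\label{thm:1}
There is an absolute constant $s$ with the following property. For almost every $h>0$ and every $R>0$, each neighbourhood of $O_h$ in $\Sigma_R(h)$ contains a neighbourhood of $O_h$ which is both open and closed in $\Sigma_R(h)$.
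\end{thm}

A connected set cannot leave a set which is open and closed, so we have the following consequence.

\begin{coro}\label{coro:2}
For almost every $h>0$, the only connected subset of $\Sigma_R(h)$ containing $O_h$ is $\{O_h\}$. In particular, there is no continuous path $[0,1]\to C^s\times C^s\times\RR$ which starts at $O_h$ and consists of non-flat standing waves for positive values of the parameter.
\end{coro}

The path in Corollary \ref{coro:2} need not be differentiable, nor a graph over the amplitude or the period. This matters, because the numerically computed branches do turn back at the resonances, and one has to exclude that a branch gets across a resonance by making a detour. For the same reason the result does not follow from any statement on the convergence of the perturbation series.

We shall prove Theorem \ref{thm:1} by a density argument near a reference depth $h_*$ satisfying two conditions.

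\begin{hyp}[Diophantine condition]\label{hyp:1}
There is $c>0$ such that $|j\tanh jh_*-n^2\tanh h_*|\ge c\,j^{-2}$ for all $j\ge1$ and $n\ge0$ with $(j,n)\neq(1,1)$.
\end{hyp}

\begin{hyp}[Twist condition]\label{hyp:2}
The number $\coth h_*$ is not a root of $9\gamma^4-18\gamma^2+1$.
\end{hyp}

Hypothesis \ref{hyp:1} holds for almost every $h_*$, even with any exponent larger than $1/2$ in place of $2$ \cite{AW}. Hypothesis \ref{hyp:2} excludes one depth.

\section{Related results in the literature}\label{sec:3}

Expansions of standing waves in powers of the amplitude go back to Rayleigh \cite{Ray} and Penney and Price \cite{PP} for deep water, and to Tadjbakhsh and Keller \cite{TK} for finite depth. Concus \cite{Co} noticed that the depths at which a divisor vanishes are dense. Amick and Toland \cite{AT} proved that the deep water expansion exists to all orders.

Existence of true solutions is due to Plotnikov and Toland \cite{PT} in finite depth and to Iooss, Plotnikov and Toland \cite{IPT} in infinite depth. Alazard and Baldi \cite{AB} included surface tension, and quasi-periodic standing waves in finite depth were constructed in \cite{BBHM}. As for nonlinear wave equations \cite{CW}, these results exclude resonant parameters and make no claim about them. The non-existence theorems of Ambrose and Wright \cite{AmW} are of a different kind: they exclude, for a class of dispersive equations, arbitrarily small solutions with a fixed typical period.

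The evidence that the gaps are real has been numerical. Disconnections of the bifurcation curves at harmonic resonances were found by Mercer and Roberts \cite{MR}, Smith and Roberts \cite{SR}, Wilkening \cite{W} and Wilkening and Yu \cite{WY}. The closest work to ours is that of Abassi and Wilkening \cite{AW}. They link individual small divisors to imperfect bifurcations, and they point out that the resonant forcing is expected not to vanish at a resonant depth. Theorem \ref{thm:1} confirms this picture at arbitrarily small amplitudes, which no computation can reach.

Several tools that we use are borrowed. The form of the linearised equations is due to Lannes \cite{La}; see also \cite{AB}. The changes of variables of Section \ref{sec:6.1} are a complexified version of those in \cite{PT,IPT}. The thin sheet equations of Section \ref{sec:5} are a variant of Ott's model \cite{Ott}. The use of potential theory in a parameter, to pass from one special value to most values, goes back in small divisor problems to Il'yashenko \cite{Il} and P\'erez-Marco \cite{PM}.

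\section{Strategy of the proof}\label{sec:4}

We select a high harmonic $\cos px\cos lt$ which becomes resonant at a small amplitude $\e_*$. Let $z$ be its amplitude. After solving the equations for the other harmonics (the \emph{range equation}), we are left with a scalar \emph{bifurcation equation} $f(z,\e)=0$. The function $f$ has a non-degenerate saddle near $(0,\e_*)$. If the critical value $\fc$ is not zero, there is a line through the saddle on which $f$ does not vanish, and any branch would have to cross this line.

The difficulty is that $\fc$ is exponentially small. When the depth moves to the value at which the harmonic is exactly resonant, $\e_*$ tends to zero, and the leading coefficient of $\fc$ is an algebraic number. In Section \ref{sec:5} we show that this number is not zero for suitable primes $p,l$. In Sections \ref{sec:6} and \ref{sec:7} we construct $\fc$ as a holomorphic function of the depth, outside small discs. In Section \ref{sec:8} we deduce a lower bound on $|\fc|$ for many real depths. Since the bound is explicit, the range equation only has to be solved up to a very small error. The proof is completed in Section \ref{sec:9}.

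\subsection{Functional setting}

For $k=(j,n)\in\ZZ^2$ write $|k|=|j|+|n|$ and $e_k=\ee^{\ii(jx+nt)}$, and let $D_x=-\ii\partial_x$. For $u=\sum u_ke_k$ set
\[
\|u\|_{y,m}=\sum_k|u_k|\,\ee^{y|k|}(1+|k|)^m,\qquad \|u\|_y=\|u\|_{y,0},\qquad |u|_m=\|u\|_{0,m}.
\]
These are Banach algebra norms, and we use them on $\TT^3$ as well. Averages are denoted by $\langle\cdot\rangle$. We fix $h_*$ satisfying Hypotheses \ref{hyp:1} and \ref{hyp:2} and put $\sigma=\min\{1,h_*\}/10$.

\begin{lemma}\label{lem:dn}
Let $0\le y\le5\sigma$ and $m\ge0$. One has $G(\eta)=|D_x|+\cR$, where $\cR$ is an integral operator in $x$. Its kernel $\cR(x,x',t)$, with the norm $\|\cdot\|_{y,m}$, is a bounded holomorphic function of the complex variables $(\eta,h)$ for $\|\eta\|_{y,m+3}+|h-h_*|$ small.
\end{lemma}

\begin{proof}
Let $w=\psi+\ii\chi$ be the trace on $\zeta=x+\ii\eta$ of the complex potential which is real on the bottom, so that $G(\eta)\psi=-\chi_x$. Reflection across the bottom and Cauchy's formula give
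\[
w=\frac1{2\pi\ii}\,{\rm p.v.}\!\int_0^{2\pi}\Big(\bar w'\,\bar\zeta'_x\cot\frac{\bar\zeta'-2\ii h-\zeta}2-w'\zeta'_x\cot\frac{\zeta'-\zeta}2\Big)dx',
\]
where the prime means evaluation at $x'$. The first kernel expands in powers of $\ee^{-2h-\eta-\eta'}\ee^{\ii(x-x')}$. The second equals
\[
\cot\frac{x'-x}2+2\partial_{x'}\log\Big(\cosh\frac{\eta'-\eta}2+\ii\cot\frac{x'-x}2\,\sinh\frac{\eta'-\eta}2\Big).
\]
Summing a finite geometric series gives $\|(\eta'-\eta)\cot\frac{x'-x}2\|_{y,m}\le C\|\eta\|_{y,m+1}$. Taking imaginary parts we therefore find $\chi=\mathcal H\psi+\mathcal K_1\psi+\mathcal K_2\chi$. Here $\mathcal H$ is the multiplier $\ii\,{\rm sgn}\,j$, and the kernels of $\mathcal K_1,\mathcal K_2$ extend holomorphically in $(\eta,h)$ with a loss of two derivatives. At $\eta=0$ the operator $1-\mathcal K_2$ is the multiplier $1+\ee^{-2|j|h}$. Thus $\cR=-\partial_x(1-\mathcal K_2)^{-1}(\mathcal K_1+\mathcal K_2\mathcal H)$, with the inverse given by a Neumann series.
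\end{proof}

We encode all the unknowns in one symmetric pair $v=(v_1,v_2)$. Write $v_1=v_{00}+v_{11}\cos x\cos t+v_1^\perp$, where $v_1^\perp$ contains the other harmonics, and set
\begin{equation}\label{eq:v}
\eta=\e(\cos x\cos t+v_1^\perp),\quad \psi=\e(-\gamma\cos x\sin t+v_2),\quad g=\gamma+v_{11},\quad \beta=-\e v_{00}.
\end{equation}
Let $F(v;\e,h)$ be the left hand side of \eqref{eq:ww} divided by $\e$. By Lemma \ref{lem:dn}, $F$ is holomorphic, also at $\e=0$, and loses at most three derivatives. Its values have the opposite parities in $t$, and we call them symmetric too. Moreover $F(0;0,h)=0$, and $F$ is equivariant under
\begin{equation}\label{eq:sym}
\e\mapsto-\e,\qquad v(x,t)\mapsto-v(x+\pi,t).
\end{equation}
The derivative of $F$ at $v=0$, $\e=0$ is
\[
L_0v=\big(\partial_tv_1^\perp-G(0)v_2,\ \partial_tv_2+\gamma v_1^\perp+v_{11}\cos x\cos t+v_{00}\big).
\]
By Hypothesis \ref{hyp:1} it is invertible on each harmonic at $h=h_*$. Hence for every $M$ and for $h$ near $h_*$ there is a \emph{Stokes polynomial} $v^M(\e,h)=O(\e)$ such that $F(v^M;\e,h)=O(\e^{M+1})$. Its coefficients are trigonometric polynomials.

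\subsection{Parameters}

The large parameter is the prime $p$, and $l$ will be of order $\sqrt p$. We set
\begin{equation}\label{eq:par}
\tau_0=p^{-1/4},\qquad J=p^{1/200},\qquad \delta=(\log p)^{-2},\qquad N=p^{K_2},\qquad \omega=p^{-Q}.
\end{equation}
The absolute constants $K_1$ (used in Section \ref{sec:8}), $K_2$, $K$, $Q$, $M=20Q$ and $s$ are chosen large, in this order. In a bound $p^C$ the exponent is absolute. It may depend on $K_1,K_2,K$, \emph{but not on $Q,M,s$}. Hence $p^C\omega$ can be made smaller than any power of $p$ which does not involve $Q$. Other constants $c,C>0$ may depend on $h_*$, and $p$ is taken large in terms of all constants and of $R$.

By Hypothesis \ref{hyp:1}, if $|h-h_*|\le C\tau_0$ then
\begin{equation}\label{eq:L0}
|L_0^{-1}|\le CJ^3\ \hbox{ for } |k|\le J,\qquad |L_0^{-1}|\le C|k|^{-1}\ \hbox{ for } |k|>J,\ |n|>|j| .
\end{equation}

\section{The resonant coefficient}\label{sec:5}

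The auxiliary notation of this section is local to it. In the expansion of $(\eta,\psi)$, the wave number $j$ first appears at order $\e^j$. Put $Z=\e\ee^{\ii x}$, $D=Z\partial_Z$ and $t_j=\tanh jh$. The terms $\e^j\ee^{\ii jx}$ of the elevation and of the potential form series
\[
\eta=\sum_{j\ge1}\eta_j(t)Z^j,\qquad \phi=\sum_{j\ge1}b_j(t)Z^j(\cosh jy+t_j\sinh jy),\qquad \eta_1=\tfrac12\cos t ,
\]
which solve the equations by themselves, with $g=\gamma$. Set $\chi=D^{-1}\phi_y$ and $\Psi=\phi_t+\frac12(\phi_y^2-(D\phi)^2)$. The equations read
\begin{equation}\label{eq:top}
\eta_t=D[\chi(\eta)],\qquad \Psi(\eta)+\gamma\eta=0,
\end{equation}
where the argument is the value substituted for the vertical variable. At order $j$ they become
\begin{equation}\label{eq:rec}
\dot\eta_j-jt_jb_j=N^{(1)}_j,\qquad \dot b_j+\gamma\eta_j=N^{(2)}_j .
\end{equation}
The right hand sides are polynomials in the quantities $\eta_i,b_i,\dot b_i,t_i$ with $i<j$, with coefficients in $\ZZ[1/2,1/(j-1)!]$. Only harmonics $\ee^{\ii nt}$ with $|n|\le j$ and $n\equiv j \pmod 2$ occur, and the determinant of \eqref{eq:rec} is $\Delta_{j,n}=j\gamma t_j-n^2$. All the coefficients are rational functions of $\gamma$.

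For odd $p,l$ with $l<p<l^2$ there is a unique depth $h_0$ at which $\Delta_{p,l}=0$, because $\tanh ph/\tanh h$ decreases from $p$ to $1$. Put $\gamma_0=\coth h_0$. The obstruction to solving \eqref{eq:rec} for $j=p$ at this depth is $\Gamma(\gamma_0)$, where
\[
\Gamma(\gamma):=\hbox{coefficient of $\ee^{\ii lt}$ in }\ \partial_tN^{(1)}_p+l^2\gamma^{-1}N^{(2)}_p .
\]

\begin{prop}\label{prop:arith}
Let $l$ be an odd prime. For all primes $p$ with $2l<p<l^2$, except at most $Cl\log^2l$ of them, one has $|\Gamma(\gamma_0)|\ge\exp(-p^{C})$. The constant $C$ is absolute.
\end{prop}

\begin{proof}
\textbf{Step 1: reduction to the leading coefficient at $\gamma=0$.}
Let $E_j$ and $O_j$ be the even and the odd part of the polynomial $(1+\gamma)^j$. Then $t_j=E_j/O_j$ for odd $j$, and $t_j=O_j/E_j$ for even $j$. Thus $\gamma_0$ is a root of
\[
l^2\gamma^{-1}O_p-pE_p=(l^2-p^2)\gamma^{p-1}+\dots+p(l^2-1),
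\]
which is an Eisenstein polynomial at $p$. So $\QQ(\gamma_0)$ embeds in a $p$-adic field in which $\gamma_0$ has positive valuation.

Let $\mathcal O$ be the localisation of $\ZZ[\gamma]$ at the ideal $(p,\gamma)$, with $\gamma$ inverted. For $2\le j<p$, both $t_j$ and $\Delta_{j,n}$ are units of $\mathcal O$. Indeed, the leading term of $t_j$ is $(j\gamma)^{\pm1}$. For odd $j$ the leading term of $\Delta_{j,n}$ is $1-n^2$, or $(j^2-1)\gamma^2/3$ if $n=\pm1$. For even $j$ it is $-n^2$, or $j^2\gamma^2$ if $n=0$. Hence $\Gamma\in\mathcal O$. It follows that $\Gamma(\gamma_0)\ne0$ as soon as the first non-zero Laurent coefficient of $\Gamma$ at $\gamma=0$ is a $p$-adic unit.

\medskip\noindent\textbf{Step 2: the limit $\gamma\to0$.}
Put $h=\ii\pi/2+\lambda$, so that $\gamma=\tanh\lambda$, and let $Y=y+\lambda$. Then
\[
\phi=\cosh(YD)P+D^{-1}\sinh(YD)W,
\]
with $P(Z,t)$ even and $W(Z,t)$ odd in $Z$. By \eqref{eq:rec}, $\Gamma$ is the harmonic $l$ of $(l^2-p\gamma t_p)\gamma^{-1}\dot b_p$. Since $p\gamma t_p=1+O(\lambda^2)$ and $b_p=p^{-1}\sinh(p\lambda)\,[Z^p]W$, we get
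\begin{equation}\label{eq:GW}
\Gamma=\ii l\,(l^2-1+O(\lambda^2))\,[Z^p\ee^{\ii lt}]\,W ,
\end{equation}
where the brackets extract a coefficient.

Write the surface as $Y=o+\lambda\varrho$, with $o$ odd and $\varrho=1+O(Z^2)$ even in $Z$. Under $(Z,Y)\mapsto(-Z,-Y)$ the function $\Psi$ is even and $\chi$ is odd. Splitting \eqref{eq:top} into its even and odd parts, we obtain four equations whose coefficients are power series in $\lambda^2$. At $\lambda=0$ they are
\begin{equation}\label{eq:sheet}
o_t=D[\chi(o)],\qquad \varrho_t=D[\varrho\,(D\phi)(o)],\qquad \Psi(o)=0,\qquad \varrho\,\Psi_Y(o)+o=0 .
\end{equation}
The correction to the third equation includes the term $\lambda\gamma(\varrho-1)$.

Let $2A(Z)\cos t$ be the first harmonic of $o$, and let $S(Z)$ be the time average of $\varrho-1$. The linear part of \eqref{eq:sheet} is $(o_t-W,\ \varrho_t-D^2P,\ P_t,\ W_t+o)$. Therefore all the equations, except the average of the third and the first harmonic of the fourth, can be solved recursively. The result is a formal series in $\lambda^2$, $A$, $S$ and their $D$-derivatives, in which the harmonic $n$ has degree at least $|n|$ in $A$.

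We compute the two remaining equations. To first order $W=-2A\sin t$, and the time average of $\Psi(o)=P_t+oW_t+\frac12W^2+\dots$ is $-A^2+\dots$. The exact linear part of the fourth equation on the first harmonic is $\lambda^{-1}\tanh\lambda-(\lambda D)^{-1}\tanh\lambda D$. Hence
\[
\lambda^2S-A^2+\dots=0,\qquad \tfrac13\lambda^2(D^2-1)A-SA+\dots=0,
\]
where the dots have degree at least three in $(\lambda^2,A,S)$. Set $Z=4\lambda^2\tilde Z$, $A=\lambda^2\tilde A$ and $S=\lambda^2\tilde S$. These equations then determine $\tilde A=\tilde Z+\dots$ and $\tilde S$ in $\QQ[[\lambda^2]][[\tilde Z]]$. At $\lambda=0$ they give $(D^2-1)\tilde A_0=3\tilde A_0^3$, that is
\[
\tilde A_0=\tilde Z/(1-\tfrac38\tilde Z^2).
\]
Consequently the harmonic $l$ of $W$ is $\lambda^{2l}(W_l[\tilde A_0]+O(\lambda^2))$. Here $W_l[A]$ is obtained by solving \eqref{eq:sheet} in positive powers of $\ee^{\ii t}$, starting from $o=A\ee^{\ii t}+\dots$. It is a differential polynomial of degree $l$, and its denominators involve only primes $\le l+1$. Each of its monomials contains $l-1$ derivatives, because \eqref{eq:sheet} is invariant under a common dilation of $Y$ and $X:=\log Z$.

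After a translation of $X$, the function $\tilde A_0$ is a multiple of $A=1/\sinh X$, and the change multiplies the coefficient we need by a $p$-adic unit. Since $(DA)^2=A^2+A^4$, the function $W_l[A]$ is a combination of the powers $A^{2i+1}$ with $i\le l-1$. For these
\begin{equation}\label{eq:res}
\Res_{X=0}A^{2i+1}=\frac{(-1)^i}{4^i}\binom{2i}i,\qquad
[Z^p]A^{2i+1}=(-2)^{2i+1}\binom{\frac{p-1}2+i}{2i}\equiv-2\Res_{X=0}A^{2i+1}
\end{equation}
modulo $p$. By \eqref{eq:GW}, it is enough that $\ii^{-1}\Res W_l[1/\sinh X]$ be a $p$-adic unit.

\medskip\noindent\textbf{Step 3: the residue.}
Pass to Lagrangian variables in \eqref{eq:sheet}: let $\dot X=-(D\phi)(o)$ and $y=o(X,t)$, with $X=\alpha+\sum_{n\ge2}X_n(\alpha)\ee^{\ii nt}$ and $y=\sum_{n\ge1}y_n(\alpha)\ee^{\ii nt}$. Then $\dot y=\phi_Y$, $\varrho X_\alpha=1$, $\ddot y=\Psi_Y$ and $\ddot X=-D\Psi=\Psi_Y\,y_\alpha/X_\alpha$. Thus
\begin{equation}\label{eq:ott}
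\ddot X=-yy_\alpha,\qquad \ddot y=-yX_\alpha .
\end{equation}
In terms of harmonics, $y_1=A$ and
\begin{equation}\label{eq:ott2}
n^2X_n=\sum_{a+b=n}y_ay_b'\quad(n\hbox{ even}),\qquad (n^2-1)y_n=\sum_{a+b=n}y_aX_b'\quad(n\ge3\hbox{ odd}).
\end{equation}
The difference $o_t-W$ is a $D$-derivative, and a residue is invariant under the formal change of variable $\alpha\mapsto X$. Since $o\,dX=yX_\alpha d\alpha=-\ddot y\,d\alpha$, we find $\Res W_l=\ii l^3\Res y_l$.

For $A=1/\sinh\alpha$ one has $y_l=\sum c_iA^{2i+1}$, with $(l-1)/2\le i\le l-1$. By \eqref{eq:ott2} the $c_i$ are $l$-adic integers. The prime $l$ divides $\binom{2i}i$ for every $i$ in this range except the first. The first coefficient is the one obtained with $A=\ee^{\alpha}$. In that case $y$ is a function of $\theta=\alpha+\ii t$ and \eqref{eq:ott} reduces to $y''=y+y^3/2$, whence $y=\ee^\theta/(1-\ee^{2\theta}/16)$. So $c_{(l-1)/2}=16^{-(l-1)/2}$. By \eqref{eq:res}, $\Res y_l$ is an $l$-adic unit. In particular it is a non-zero rational number.

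By induction in \eqref{eq:ott2}, its modulus is at most $(Cl)^{Cl}$ and its denominator divides $4^l\prod_{2\le n\le l}(n^2(n^2-1))^{\lfloor l/n\rfloor}$. Its numerator therefore has at most $Cl\log^2l$ prime factors. For all other primes $p>2l$ we conclude that $\Gamma(\gamma_0)\neq0$.

\medskip\noindent\textbf{Step 4: the lower bound.}
The $O(p^2)$ numbers $\gamma_0^{\pm1}$, $1/p!$, $t_j$ and $\Delta_{j,n}^{-1}$, with $2\le j<p$, belong to a field of degree at most $2p$ containing $\ii$. They have logarithmic height at most $p^C$. For a place $w$ of this field let $H_w$ be the maximum of $1$, of their absolute values, and of $\ee^p$ if $w$ is archimedean. Every term of $N_j^{(1)}$ and $N_j^{(2)}$ has at least two factors, of total order $j$. By induction, the coefficients of order $j$ are bounded by $H_w^{C(2j-1)}$. Summing over the places, the height of $\Gamma(\gamma_0)$ is at most $p^C$, and Liouville's inequality gives the assertion.
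\end{proof}

\section{The linearised operator}\label{sec:6}

\subsection{Normal form for positive wave numbers}\label{sec:6.1}

Let
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x,\qquad a=g+B_t+VB_x ,
\]
and write $\nabla=\partial_t+V\partial_x$, $\nabla'=\partial_t+\partial_x\circ V$. The derivative of $G(\eta)\psi$ in the direction $\hat\eta$ is $-G(\eta)(B\hat\eta)-(V\hat\eta)_x$ \cite{La}. By analyticity this also holds for complex data. It follows that the derivative $L$ of \eqref{eq:ww} with respect to $(\eta,\psi)$ factorises as
\[
L=\cA_1\diag(\nabla'a^{-1}\nabla+G(\eta),\,1)\,\cB_1 ,
\]
where, with $w=\hat\psi-B\hat\eta$,
\[
\cB_1(\hat\eta,\hat\psi)=(w,\ a\hat\eta+\nabla w),\qquad
\cA_1^{-1}(f_1,f_2)=(\nabla'a^{-1}(f_2-Bf_1)-f_1,\ f_2-Bf_1).
\]
The operators $\cA_1^{\pm1}$ and $\cB_1^{\pm1}$ are differential operators of first order. Let $L_+$ be obtained from $L$ by replacing $G(\eta)$ with $D_x$, and put $P_+=\nabla'a^{-1}\nabla+D_x$.

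In this subsection $\sigma/2\le y\le5\sigma$ and $\rho:=|\e|+\|v\|_y\le p^{-1/10}$. We write $\Phi^*u=u\circ\Phi$.

\begin{lemma}\label{lem:nf}
There are a map $\Phi$, functions $\fm_1,\fm_2,q$ and numbers $\mu,\kappa$, all holomorphic in $(v,\e,h)$, such that
\[
P_+=\Phi^*\,\fm_1\,(D_x+\mu^{-1}\partial_t^2+\kappa+q)\,\fm_2\,(\Phi^*)^{-1}.
\]
The function $q$ has zero time average. The quantities $\Phi-{\rm id}$, $\fm_i-1$, $q$, $\mu-\gamma$ and $\kappa$ are $O(\rho\delta^{-C})$ in the norm $\|\cdot\|_{y-C\delta}$. All the factors commute with time reversal. For real data, $\Phi,q,\mu,\kappa$ are real and the factors commute with $u(x,t)\mapsto\overline{u(-x,t)}$.
\end{lemma}

\begin{proof}
Solve $X_t=V(X,t)$ with $X(\alpha,0)=\alpha$. Since $V$ is odd in $t$, the solution is even in $t$, hence $2\pi$-periodic. In the variables $(\alpha,t)$ the operator $X_\alpha P_+$ becomes $\partial_t\tilde a^{-1}\partial_t+D_\alpha$, with $\tilde a=a(X,t)/X_\alpha$.

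Next let $\varpi(\alpha)$ be the time average of $\sqrt{\tilde a}$, and take $\theta=\varpi^{-1}\int_0^t\sqrt{\tilde a}\,dt$ as the new time. The operator becomes
\[
\varpi^{-2}(\partial_\theta^2+\mathfrak b\,\partial_\theta)+D_\alpha,\qquad \mathfrak b=-\partial_\theta\log\theta_t-\ii\varpi^2\theta_\alpha .
\]
As $\theta_\alpha$ is odd in $\theta$, the function $\theta_t^{1/2}\exp(\frac\ii2\varpi^2\int_0^\theta\theta_\alpha d\theta)$ is periodic. Conjugation by it gives $\varpi^{-2}\partial_\theta^2+D_\alpha+q_1$. For real data the last two steps together are unitary, so $q_1$ is real.

Put $\mu^{-1}=\langle\varpi^{-2}\rangle$, take $\mu\int_0^\alpha\varpi^{-2}d\alpha$ as the new space variable and multiply the operator by $\varpi^2/\mu$. The principal part now has constant coefficients. A conjugation by a function of the space variable alone makes the time average of the potential constant. This constant is
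\begin{equation}\label{eq:kappa}
\kappa=\langle q_1\rangle=-\tfrac14\langle\varpi^{-2}\mathfrak b^2\rangle ,
\end{equation}
with averages in $(\alpha,\theta)$. Each change of variables differs from the identity by $O(\rho\delta^{-C})$, which is much smaller than $\delta^2$. The bounds then follow from Cauchy estimates. The symmetries are preserved at every step.
\end{proof}

\begin{lemma}\label{lem:qm}
For every $n\in\ZZ$ there are a number $r_n=r_{-n}$ and functions $\chi_n,R_n$, holomorphic in $(v,\e,h)$, such that for all $k=(j,n)$
\[
(D_x+\mu^{-1}\partial_t^2+\kappa+q)\,e_k(1+\chi_n)=\Lambda_k\,e_k(1+\chi_n)+e_kR_n,\qquad \Lambda_k:=j-\frac{n^2}\mu+\kappa+r_n .
\]
With $y'=y-C\delta$ one has
\[
\|\chi_n\|_{y'}\le C\|q\|_{y'},\qquad |r_n|\le\frac{C\|q\|_{y'}^2}{1+|n|},\qquad \|R_n\|_{y'-\delta}\le C\|q\|_{y'}\ee^{-c\delta|n|}.
\]
For real data $r_n$ is real.
\end{lemma}

\begin{proof}
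Let $\Pi$ be the projection on the harmonics $0<|k'|\le c|n|$. For small $c$, on these harmonics the multiplier $T=j'-(2nn'+n'^2)/\mu$ has modulus at least $1$, and at least $c|n|$ if $n'\ne0$. Solve
\[
\Pi(T+q-r_n)\chi_n=-\Pi q,\qquad r_n=\langle q\chi_n\rangle,\qquad \chi_n=\Pi\chi_n
\]
by contraction. Then $R_n$ is the part of $q(1+\chi_n)$ with $|k'|>c|n|$. Only the harmonics of $\chi_n$ with $n'\neq0$ contribute to $r_n$, and these are $O(\|q\|_{y'}/|n|)$. For real data $r_n$ is an eigenvalue of a Hermitian matrix.
\end{proof}

We call a matrix $T$, indexed by $\ZZ^2$ and with scalar or $2\times2$ entries, \emph{moderate} or \emph{small} if, respectively,
\[
|T_{kk'}|\le p^C\ee^{-(y-C\delta)|k-k'|+C\delta^2|k'|}\qquad\hbox{or}\qquad |T_{kk'}|\le p^{-c}\ee^{-(y-C\delta)|k-k'|}.
\]
Sums and products of boundedly many moderate matrices are moderate. A moderate matrix maps the norm $\|\cdot\|_{y'+C\delta^2}$ to $\|\cdot\|_{y'}$ with bound $p^C$, for $0\le y'\le y-C\delta$. A small matrix has norm $o(1)$ for each of these norms and on each Sobolev space. If $T$ is small, so is $(1+T)^{-1}-1$.

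Differential operators with our coefficients are moderate. So are $(\Phi^*)^{\pm1}$, because $\Phi^*e_{k'}/e_{k'}$ is bounded by $\ee^{\delta^2|k'|}$ on the strip of width $y-C\delta$. The operator $\cU:e_k\mapsto e_k(1+\chi_n)$ differs from the identity by a small matrix. Hence
\begin{equation}\label{eq:fact}
L_+=\cA(\Lambda+\cE)\cB,\qquad \cA=\cA_1\Phi^*\diag(\fm_1\cU,1),\qquad \cB=\diag(\cU^{-1}\fm_2,1)(\Phi^*)^{-1}\cB_1,
\end{equation}
with $\cA^{\pm1}$ and $\cB^{\pm1}$ moderate. Here $\Lambda$ acts as $\Lambda_k$ on the first component and as the identity on the second. The matrix $\cE$ acts on the first component only. It is small, and its column $k'$ carries an additional factor $\ee^{-c\delta|n'|}$.

\subsection{The small divisors along a resonance curve}

For $v=v^M(\e,h)$, Lemmas \ref{lem:nf} and \ref{lem:qm} hold on a fixed neighbourhood of $(0,h_*)$, with a small constant in place of $\delta$. By \eqref{eq:sym}, the numbers $\mu,\kappa,r_n,\Lambda_k$ are then holomorphic functions of $\tau=\e^2$ and $h$, and $r_n=O(|\tau|/(1+|n|))$.

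\begin{lemma}\label{lem:twist}
One has $\mu=\gamma+\mu_1\tau+O(\tau^2)$ and $\kappa=\kappa_1\tau+O(\tau^2)$, where
\[
\mu_1=-\frac\gamma{32}(9\gamma^4-18\gamma^2+1),\qquad \kappa_1=\frac1{64}(\gamma-\gamma^{-1})^3 .
\]
\end{lemma}

\begin{proof}
Neither $\mu$ nor \eqref{eq:kappa} changes if the particles are relabelled. We may thus take $X=\alpha-\e\gamma\sin\alpha\cos t+O(\e^2)$ and $Y:=\eta(X,t)=\e\cos\alpha\cos t+O(\e^2)$. Up to $O(\e^3)$ one has $\tilde a=(g+Y_{tt})/X_\alpha$. The frequency correction of Tadjbakhsh and Keller \cite{TK} reads, in our units,
\[
g=\gamma(1+g_2\e^2+O(\e^4)),\qquad g_2=-\tfrac1{32}(9\gamma^4-12\gamma^2-3-2\gamma^{-2}).
\]
Let $\hat\gamma=\gamma-\gamma^{-1}$. Then $\log(\tilde a/\gamma)=\e\hat\gamma\cos\alpha\cos t+\e^2a_2+O(\e^3)$, with $\langle a_2\rangle=g_2+(\gamma^2-\gamma^{-2})/8$. Hence $\mu_1/\gamma=\langle a_2\rangle+\hat\gamma^2/16$, which is the first formula. Moreover $\mathfrak b=\frac12\e\hat\gamma(\cos\alpha+\ii\gamma\sin\alpha)\sin\theta+O(\e^2)$, and \eqref{eq:kappa} gives the second.
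\end{proof}

From now on $\mu_1$ and $\kappa_1$ denote the values at $h_*$. By Hypothesis \ref{hyp:2} we have $\mu_1\neq0$, and $\kappa_1>0$. We write $k_*=(p,l)$.

\begin{lemma}\label{lem:div}
There are arbitrarily large pairs of primes $p,l$ for which the bound of Proposition \ref{prop:arith} holds, together with the following properties.
\begin{enumerate}
\item The equation $\Lambda_{k_*}(\tau,h)=0$ defines a holomorphic function $h=H(\tau)$ on $|\tau|\le\tau_0$, real for real $\tau$. One has $\tanh H(0)=p/l^2$ and $|H-h_*|\le C\tau_0$. The derivative $H'$ equals a non-zero constant up to $o(1)$.
\item Let $D_k(\tau)=\Lambda_k(\tau,H(\tau))$, with $|k|>J/10$ and $k\neq(p,\pm l)$. Either $|D_k|\ge1/(2l)$ on the whole disc, or $|n|\ne l$ and
\begin{equation}\label{eq:Dk}
D_k'(\tau)=\kappa_1(1-n^2/l^2)(1+\theta_k(\tau)),\qquad|\theta_k|\le1/2 .
\end{equation}
If $|n|\ge2l$, then \eqref{eq:Dk} holds with $\theta_k=o(1)$.
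\end{enumerate}
\end{lemma}

\begin{proof}
Take a large prime $l$ and a large constant $C_0$. By Ingham's theorem \cite{In}, the prime number theorem holds in the intervals $[x,x+x^{3/4}]$. So there are at least $c\,l^{3/2}/\log l$ primes $p$ with $0\le p-l^2\tanh h_*\le l^{3/2}$. We discard the exceptions of Proposition \ref{prop:arith}. We also discard the $O(l^{1/2})$ integers $p$ for which $pn^2/l^2$ is within $1/l$ of an integer for some $n$ with $0<|n-l|\le C_0$. Some prime remains.

The first assertion follows from the implicit function theorem applied to $1/\mu=(p+\kappa+r_l)/l^2$. Along the curve
\[
D_k=j-\frac{pn^2}{l^2}+\Big(1-\frac{n^2}{l^2}\Big)\kappa+r_n-\frac{n^2}{l^2}r_l .
\]
If $|n|<c\sqrt J$ or $|n|=l$, then $|D_k|\ge1$. If $0<||n|-l|\le C_0$, then $|D_k|\ge1/l-O(\tau_0/l)$. In the other cases the derivative of the last two terms is $O(1/|n|+n^2/l^3)$. This is small compared with $|1-n^2/l^2|$ when $C_0$ is large.
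\end{proof}

Fix such a pair $p,l$, and define
\[
\Omega=\{|\tau|<\tau_0:\ |D_k(\tau)|>2p^{-K}\hbox{ for }J/10<|k|\le N,\ k\ne(p,\pm l)\}.
\]
The functions $D_k$ are real on the real axis. By \eqref{eq:Dk}, the complement of $\Omega$ in the disc is covered by at most $CN^2$ discs of radius $p^{1-K}$ \emph{centred on the real axis}. We call them the exceptional discs. Since $D_{(4p,2l)}(0)=0$, one has $|\tau|\ge p^{-K-1}$ on $\Omega$.

\subsection{An approximate inverse}

Let $\cA_0,\cB_0$ be the operators \eqref{eq:fact} at $v=v^M(\e,h)$. Let $\cS$ be the projection on symmetric pairs, that is the average over the group of order four generated by the space and time reflections. Define
\[
\fe_+=-\ii\cA_0(e_{k_*},0),\qquad \fe=4\cS\fe_+,\qquad \ell(Y)=\ii\,\big((\cB_0Y)_1\big)_{k_*}.
\]
The vector $\fe$ and the functional $\ell$ depend holomorphically on $(\e,h)$. For real parameters $\fe$ is real, and $\ell$ is real on real symmetric pairs. For $0\le y\le4\sigma$,
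\begin{equation}\label{eq:el}
\|\fe\|_y\le\ee^{(y+o(1))p},\qquad|\ell(Y)|\le\ee^{-(y-o(1))p}\|Y\|_y .
\end{equation}
The range equation is $\cF=0$, where
\[
\cF(v;z,\e,h):=F(v;\e,h)+(\ell(v)-z)\,\fe .
\]
Let $\cL=\partial_v\cF$.

\begin{prop}\label{prop:inv}
Let $|\e|\le2\sqrt{\tau_0}$, $|h-h_*|\le C\tau_0$, $\sigma/2\le y\le4\sigma$ and $\|v-v^M\|_y\le\omega$. Assume that at $(v,\e,h)$
\begin{equation}\label{eq:mel}
|\Lambda_{k_*}|\le1/2,\qquad|\Lambda_k|\ge p^{-K}\quad\hbox{for }J/10<|k|\le N,\ k\neq(p,\pm l).
\end{equation}
Then there are operators $E,E'$ on symmetric pairs, holomorphic in $(v,\e,h)$, real for real data and independent of $y$, with the following properties for $0\le y'\le y-C\delta$.
\begin{enumerate}
\item $\|EY\|_{y'}+\|E'Y\|_{y'}\le p^C\|Y\|_{y'+C\delta^2}$.
\item $\|(\cL E-1)Y\|_{y'}+\|(E'\cL-1)Y\|_{y'}\le\ee^{-\delta N/2}\|Y\|_{y'+2\delta}$.
\item If $\|Y\|_{\sigma/4}\le\ee^{Cp}$ and $\|\cL Y-\fe\|_{\sigma/4}\le\ee^{-\delta N/4}$, then $\ell(Y)=(1+\Lambda_{k_*})^{-1}+O(p^C\omega)$.
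\item If the data are real and moreover $|\Lambda_k|\ge|k|^{-K}$ for $|k|>N$, then $\|Y\|_{L^2}\le p^C|\cL Y|_{K+3}$ for every symmetric $Y$ with $|Y|_{K+6}<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $\cL$ to all pairs so that it commutes with the reflections. It is the sum of $L$, of terms which factor through the harmonics $|k|\le2$, and of the four reflected copies of $\fe_+\otimes\ell$.

\medskip\noindent\textbf{Step 1: an invertible model.}
Let $\Pi_*$ be the projection on the harmonics $(p,\pm l)$ of the first component. Write the sum of $\fe_+\otimes\ell$ and its time reflection as $\cA(\Pi_*+\cN)\cB$. By Cauchy estimates, the objects of Lemmas \ref{lem:nf} and \ref{lem:qm} at $v$ and at $v^M$ differ by $O(p^C\omega)$. In the products $\cA^{-1}\cA_0$ and $\cB_0\cB^{-1}$, the two changes of variables combine into a single one which is $O(p^C\omega)$-close to the identity. It multiplies $e_{\pm k_*}$ by an analytic function $1+O(p^C\omega)$. Hence $\cN$ is $O(p^C\omega)$, and its entries decay at the rate $y-C\delta$ as either index moves away from the corresponding site $(p,\pm l)$.

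Define $\Lambda'$ from $\Lambda$ by adding $1$ at $(p,\pm l)$, and by replacing $\Lambda_k$ with $1$ for $|k|\le J/10$ and for $|k|>N$. If $|\Lambda'_k|<1$, then $|n|\ge c\sqrt J$ and $|k|\le Cn^2$. The factor $\ee^{-c\delta|n|}$ in $\cE$ then beats the divisor. So $(\cE+\cN)\Lambda'^{-1}$ is small, and the operator $\cL_+:=\cA(\Lambda'+\cE+\cN)\cB$ has the moderate inverse
\begin{equation}\label{eq:M}
\cM=\cB^{-1}\Lambda'^{-1}\big(1+(\cE+\cN)\Lambda'^{-1}\big)^{-1}\cA^{-1}.
\end{equation}

\medskip\noindent\textbf{Step 2: comparison with the model.}
Write $\cL-\cL_+=\Delta+\Delta_\infty$, where $\Delta_\infty$ comes from the modification at $|k|>N$. Let $\Theta$ be the multiplier $\exp(-\delta\max\{j-J/10,0\})$. Then $\Delta$ is a sum of boundedly many terms $T_1\Theta T_2$ with $T_1,T_2$ moderate. For the term containing $\cR$ this follows from the bound
\begin{equation}\label{eq:R}
|\cR_{kk'}|\le C\ee^{-(y-\delta)(|j|+|j'|+|n-n'|)}
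\end{equation}
of Lemma \ref{lem:dn}. Each other term factors through harmonics with $j\le J/10$. These terms come from $|D_x|-D_x$, from the low harmonics, and from the two rank-one terms at $(-p,\pm l)$.

Let $\Pi_+$ be the projection on the cone $\{j\ge|n|,\ |k|>J\}$. For $k$ in this cone and any $k''$,
\begin{equation}\label{eq:cone}
\Theta_{k''}\,\ee^{-\delta|k-k''|}\le\ee^{-\delta(j-J/10)}\le\ee^{-2\delta|k|/5}.
\end{equation}
This absorbs the factor $p^C\ee^{C\delta^2|k|}$. Hence $\Delta\cM\Pi_+$ and $\Pi_+\cM\Delta$ are small.

Let $\Pi_0$ be the projection on the complement of the cone and of its mirror image. The entries of $\partial_vF-L_0$ are bounded by $\rho\delta^{-C}(1+|k|+|k'|)\ee^{-(y-C\delta)|k-k'|}$. The sites $(\pm p,\pm l)$ are at distance at least $p/2$ from the range of $\Pi_0$. By \eqref{eq:L0}, the operators $(\cL-L_0)L_0^{-1}\Pi_0$ and $L_0^{-1}\Pi_0(\cL-L_0)$ therefore have norm $o(1)$ on symmetric pairs, for the norms $\|\cdot\|_{y'}$ and in $L^2$.

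\medskip\noindent\textbf{Step 3: conclusion.}
On symmetric pairs $\Pi_0+2\cS\Pi_+=1$. Set
\[
E_0=L_0^{-1}\Pi_0+2\cS\cM\Pi_+,\qquad E_0'=L_0^{-1}\Pi_0+2\cS\Pi_+\cM .
\]
Then $\cL E_0=1+S+2\cS\Delta_\infty\cM\Pi_+$ and $E_0'\cL=1+S'+2\cS\Pi_+\cM\Delta_\infty$, where $S$ and $S'$ have norm $o(1)$. The last terms factor through the harmonics $|k|>N$, so they are $O(p^C\ee^{-\delta N})$ with a loss $2\delta$ of width. Thus $E=E_0(1+S)^{-1}$ and $E'=(1+S')^{-1}E_0'$ satisfy 1 and 2. They are real for real data because every factor commutes with $u\mapsto\overline{u(-x,t)}$.

To prove 3, note that 1 and 2 give $\|Y\|_0\le p^C\ee^{C\delta^2p}$. Write
\[
\ell(Y)=\ell(\cM\cL Y)-\ell(\cM(\Delta+\Delta_\infty)Y).
\]
By \eqref{eq:cone} with $k=k_*$, the last term is $O(\ee^{-\delta p/4})$. The same bound holds for the contribution to $\ell(\cM\fe)$ of the two copies of $\fe_+$ at $(-p,\pm l)$. The columns $(p,\pm l)$ of $\cE+\cN$ are $O(p^C\omega)$. By \eqref{eq:M} and Step 1, the other two copies therefore contribute $(1+\Lambda_{k_*})^{-1}+O(p^C\omega)$.

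To prove 4, repeat the construction without modifying $\Lambda_k$ for $|k|>N$. Then $\Delta_\infty=0$ and $E_0'\cL=1+S'$. Now $\Phi$ is a real diffeomorphism, so $(\Phi^*)^{\pm1}$ are bounded on Sobolev spaces. By \eqref{eq:M}, $E_0'$ maps $H^{K+2}$ to $L^2$ with norm at most $p^C$. This gives the estimate for trigonometric polynomials, and by density in general.
\end{proof}

\section{The range equation and the bifurcation equation}\label{sec:7}

Let $\tau\in\Omega$ and $h=H(\tau)$. We use the branch of $\sqrt\tau$ which is positive on the positive axis, with the cut on the negative imaginary axis. Put $d=p^{-K}N^{-3}$ and consider
\begin{equation}\label{eq:dom}
|\e-\sqrt\tau|\le d,\qquad|z|\le\ee^{-1.1\sigma p}.
\end{equation}
If $\|v-v^M\|_{\sigma/2}\le\omega$, then $\Lambda_k-D_k(\tau)=O((1+n^2)(d+p^C\omega))$. Hence \eqref{eq:mel} holds.

\begin{lemma}\label{lem:range}
There is a symmetric pair $v(z,\e)$, holomorphic in $(z,\e,\tau)$ and real for real $z,\e$ and $\tau>0$, such that
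\[
\|v-v^M\|_{0.9\sigma}\le\omega,\qquad\|\cF(v;z,\e,h)\|_{0.9\sigma}\le\ee^{-\delta N/2}.
\]
For $z=0$ the same bounds hold with the width $2.9\sigma$.
\end{lemma}

\begin{proof}
Start from $v^{(0)}=v^M$ and set $v^{(\nu+1)}=v^{(\nu)}-E\,\cF(v^{(\nu)})$, with $E$ computed at $v^{(\nu)}$. Let $y_\nu=y_0-C\nu\delta$, where $y_0=\sigma$, or $y_0=3\sigma$ if $z=0$. Let $a_\nu=\|\cF(v^{(\nu)})\|_{y_\nu}$. By \eqref{eq:el} and the choice $M=20Q$ we have $a_0\le\omega^2$. Proposition \ref{prop:inv} and Taylor's formula give
\[
\|v^{(\nu+1)}-v^{(\nu)}\|_{y_{\nu+1}}\le p^Ca_\nu,\qquad a_{\nu+1}\le p^Ca_\nu^2+\ee^{-\delta N/2}a_\nu .
\]
The iterates therefore stay within $\omega$ of $v^M$. After $\lceil\log_2N\rceil$ steps one has $a_\nu\le\ee^{-\delta N/2}$, and we stop. The total loss of width is $O(\delta\log p)=o(1)$.
\end{proof}

Define the bifurcation function $f(z,\e)=z-\ell(v(z,\e))$, so that
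\begin{equation}\label{eq:Ff}
F(v(z,\e);\e,h)=f(z,\e)\,\fe+O(\ee^{-\delta N/2}).
\end{equation}
We say that a holomorphic function on a bidisc is a \emph{standard saddle} if it becomes $\xi_1\xi_2+o(1)$, uniformly, after rescaling to the unit bidisc and multiplying by a constant. By Cauchy estimates, such a function has exactly one critical point in the bidisc of half the size. In the rescaled variables its gradient has a Lipschitz inverse there.

\begin{lemma}\label{lem:saddle}
The function $f$ is a standard saddle on $|z|\le\ee^{-2\sigma p}$, $|\e-\sqrt\tau|\le d$. At its critical point $(z_*,\e_*)$ one has
\begin{equation}\label{eq:hess}
\e_*=\sqrt\tau+O(p^C\omega),\qquad|f_{z\e}|\ge p^{-C},\qquad|f_{\e\e}|\le\ee^{-\sigma p}.
\end{equation}
The critical value $\fc(\tau)=f(z_*,\e_*)$ is holomorphic in $\tau$, and $|\fc|\le1$. For $\tau>0$ the numbers $z_*,\e_*,\fc$ are real.
\end{lemma}

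\begin{proof}
By \eqref{eq:el} and Lemma \ref{lem:range}, $|f|\le\ee^{-0.8\sigma p}$ on \eqref{eq:dom}, and $|f(0,\e)|\le\ee^{-2.8\sigma p}$. Hence, on the smaller bidisc,
\[
f(z,\e)=f_z(0,\e)\,z+O(\ee^{-2.5\sigma p}).
\]
By Cauchy estimates, $Y=\partial_zv(0,\e)$ satisfies the hypotheses of item 3 of Proposition \ref{prop:inv}. Thus
\[
f_z(0,\e)=1-\ell(Y)=\frac{\Lambda_{k_*}(\e^2,h)}{1+\Lambda_{k_*}(\e^2,h)}+O(p^C\omega).
\]
Finally $\Lambda_{k_*}(\e^2,h)=l^2\mu_1\gamma^{-2}(\e^2-\tau)(1+o(1))$, and $d\ll p^{-(K+1)/2}\le|\sqrt\tau|$. All the assertions follow, the last one by uniqueness of the critical point.
\end{proof}

\section{A lower bound on the critical value}\label{sec:8}

\begin{prop}\label{prop:lower}
The set $T_0=\{\tau\in\Omega\cap[\tau_0/4,\tau_0/2]:\ |\fc(\tau)|\le\ee^{-\sqrt N}\}$ has measure at most $\tau_0/10$.
\end{prop}

The point $\tau=0$, where Proposition \ref{prop:arith} gives information, is hidden in an exceptional disc. The reason is that the sites $k_\nu=(p\nu^2,l\nu)$ are all nearly resonant there. We first study a neighbourhood of this point through a finite-dimensional truncation.

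\subsection{The neighbourhood of the resonant depth}\label{sec:8.1}

Choose $N_1$ within $p$ of $p^{K_1}$, so that no $|k_\nu|$ is within $p/4$ of $N_1$. In this subsection the exponents $C$ are independent of $K_1,K_2,K$. Let $\bar F$ be the restriction and projection of $F$ to the harmonics $|k|\le N_1$. The depth $h_0$ of Section \ref{sec:5} satisfies $h_0=H(0)+O(\ee^{-cp})$.

At $h=h_0$, the blocks of $L_0$ with $|k|\le N_1$ and $(|j|,|n|)\neq k_\nu$ have inverses bounded by $N_1^C$. For $|j|\le J$ this follows from Hypothesis \ref{hyp:1}. For $|j|>J$ the divisor is $|j|-pn^2/l^2$, up to an error smaller than any power of $1/p$. This number is a multiple of $l^{-2}$. It vanishes only at the sites $k_\nu$, because $p$ and $l$ are distinct primes.

Let $\zeta_\nu$ be the coefficient of $\cos(p\nu^2x)\sin(l\nu t)$ in $v_2$. By the implicit function theorem we solve all the equations $\bar F=0$, except for the coefficients of the same harmonics in the first component. Call these coefficients $-\varphi_\nu(\zeta;\e,h)$. They are holomorphic and bounded by $N_1^C$ on a polydisc of radius $N_1^{-C}$ about $(0,0,h_0)$. Each power of $\e$ shifts the wave number by at most one. Together with Schwarz's lemma, this gives
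\begin{equation}\label{eq:phi}
\varphi_\nu(0;\e,h)=O\big((N_1^C|\e|)^{p-1}\big),\qquad
\partial_{\zeta_{\nu'}}\varphi_\nu(0;\e,h)=O(N_1^C|\e|^{20})\quad(\nu\ne\nu').
\end{equation}
The coefficient $\tilde\Gamma$ of $\e^{p-1}$ in $\varphi_1(0;\e,h_0)$ is the residual of the first equation \eqref{eq:rec} when the second is satisfied. Hence $|\tilde\Gamma|\ge|\Gamma(\gamma_0)|/l$. By \eqref{eq:sym}, the diagonal derivative $\partial_{\zeta_\nu}\varphi_\nu(0;\e,h)$ is a function $d_\nu(\e^2,h)$, and
\[
d_\nu(0,h)=p\nu^2\tanh(p\nu^2h)-l^2\nu^2\tanh h .
\]

\begin{lemma}\label{lem:grad}
The gradient of $d_\nu$ at $(0,h_0)$ equals that of $\Lambda_{k_\nu}$ at $(0,H(0))$, up to $O(\ee^{-cp})$.
\end{lemma}

\begin{proof}
For the derivative in $h$ this is explicit. For the other one we compute modulo $\e^3$. At $\zeta=0$ the partial solution equals $v^M$. The Taylor coefficients of the objects of Lemmas \ref{lem:nf} and \ref{lem:qm} are trigonometric polynomials of bounded degree, so the column $k_\nu$ of $\cE$ vanishes. The pair $Y=\cS\cB_0^{-1}(e_{k_\nu},0)$ is supported at bounded distance from $k_\nu$ and its reflections. By \eqref{eq:fact} and \eqref{eq:R},
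\[
\partial_v\bar F\,Y=\Lambda_{k_\nu}\,\cS\cA_0(e_{k_\nu},0)+O(\ee^{-cp}).
\]
Eliminate the non-resonant components from this identity and use \eqref{eq:phi}. We obtain $d_\nu=\Lambda_{k_\nu}(1+u_1\e+u_2\e^2)+O(\ee^{-cp})$ modulo $\e^3$, with $|u_1|+|u_2|\le N_1^C$. Since $\Lambda_{k_\nu}(0,h_0)=O(\ee^{-cp})$, the assertion follows.
\end{proof}

Let $\tau_1=N_1^{-C}$, with $C$ large. For $|\tau|\le\tau_1$, define $H_1(\tau)$ by $d_1(\tau,H_1(\tau))=0$ and $H_1(0)=h_0$. Put $\vartheta=p(1-\tanh ph_0)$, which lies between $\ee^{-Cp}$ and $\ee^{-cp}$. Lemmas \ref{lem:grad} and \ref{lem:div} give
\begin{gather}
H_1(\tau)-H(\tau)=O(\ee^{-cp}+N_1^C|\tau|^2),\label{eq:HH}\\
d_\nu(\tau,H_1(\tau))=\nu^2\vartheta(1+o(1))-(\nu^2-1)\kappa_1\tau(1+o(1)),\qquad\nu\ge2 .\notag
\end{gather}
Since $1<\nu^2/(\nu^2-1)\le4/3$, all these divisors have modulus at least $c|\tau|$ outside the single disc $\mathcal K=\{|\kappa_1\tau/\vartheta-7/6|\le1/2\}$.

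Let $0<|\tau|<\tau_1$, $\tau\notin\mathcal K$, $\e_0=\sqrt\tau$ and $h=H_1(\tau)$. For $|\e-\e_0|\le|\e_0|^2$ and $|\zeta|\le|\e_0|^{10}$, we solve the equations $\varphi_\nu=0$, $\nu\ge2$, for $\zeta_2,\zeta_3,\dots$ by contraction, using \eqref{eq:phi}. Then $\varphi_1$ becomes a function
\[
f_1(\zeta_1,\e)=d_1(\e^2,h)\,\zeta_1+O(|\e_0|^{19}),
\]
which is a standard saddle. Let $\fc_1(\tau)$ be its critical value. By \eqref{eq:sym} it does not depend on the sign of $\e_0$.

Put $\Upsilon=(N_1^C|\e_0|)^{p-1}$. By \eqref{eq:phi}, $f_1(0,\e)=\varphi_1(0;\e,h)+O(|\e_0|\Upsilon)=O(\Upsilon)$. The equation $\partial_\e f_1=0$ then shows that $\zeta_1=O(|\e_0|^{-C}\Upsilon)$ at the critical point $(\zeta_1,\e)$. Hence $\fc_1=\varphi_1(0;\e,h)+O(|\e_0|\Upsilon)$. We conclude that
\begin{equation}\label{eq:C}
\mathfrak C(\tau):=\tau^{-(p-1)/2}\fc_1(\tau)\ \hbox{ is holomorphic on }\{|\tau|<\tau_1\}\setminus\mathcal K,\quad|\mathfrak C|\le N_1^{Cp},\quad\mathfrak C(0)=\tilde\Gamma .
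\end{equation}

\subsection{Proof of Proposition \ref{prop:lower}}

Suppose that $T_0$ has measure larger than $\tau_0/10$.

\medskip\noindent\textbf{Step 1: from the real axis to the half-plane.}
The function $\log|\fc|$ is subharmonic and non-positive on the upper half of $\Omega$. Let $|\tau'|\le\tau_1$ and ${\rm Im}\,\tau'\ge\tau_1/4$. A Brownian motion started at $\tau'$ leaves the half-disc of radius $\tau_0$ through $T_0$ with probability at least $c\tau_1$. The exceptional discs are centred on the real axis, so it hits one of them first with probability at most $CN^2p^{1-K}/\tau_1$. This is $o(\tau_1)$ for large $K$. Hence, for large $K_2$,
\begin{equation}\label{eq:small}
\log|\fc(\tau')|\le-c\,\tau_1\sqrt N\le-N_1 .
\end{equation}

\medskip\noindent\textbf{Step 2: from $\fc$ to $\fc_1$.}
Let $\tau$ belong to $\mathcal D=\{|\tau-\ii\tau_1/2|\le\tau_1/8\}$. By \eqref{eq:HH}, $H_1(\tau)=H(\tau')$ with $\tau'=\tau+O(N_1^C\tau_1^2)$. So \eqref{eq:small} applies, and $\e_*(\tau')=\e_0+o(|\e_0|^2)$.

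Let $\bar v(z,\e)$ be the truncation to $|k|\le N_1$ of the pair given by Lemma \ref{lem:range} at $\tau'$. It is $O(|\e_0|)$, and its coordinates $\zeta_\nu$ are exponentially small in $p$. It thus lies in the region considered in Section \ref{sec:8.1}. By \eqref{eq:Ff}, \eqref{eq:small} and Cauchy estimates, the function $\bar F(\bar v(z,\e);\e,h)$ and its first derivatives are $O(\ee^{-\sigma N_1/2})$ at $(z_*,\e_*)$.

In that region, $\zeta_1$ and the components of $\bar F$ that we have solved form a system of coordinates, with distortion at most $p^C$. The function $-f_1$ is the remaining component when the solved ones are set to zero. Hence $f_1(\zeta_1(\bar v(z,\e)),\e)$ and its first derivatives are $O(p^C\ee^{-\sigma N_1/2})$ at $(z_*,\e_*)$.

At this point $\ell(\partial_zv)=1$, so $\|\partial_z\bar v\|_0\ge\ee^{-Cp}$ by \eqref{eq:el}. The other coordinates have much smaller derivatives, and therefore $|\partial_z\zeta_1(\bar v)|\ge\ee^{-Cp}$. It follows that $f_1$ and its gradient are $O(\ee^{-\sigma N_1/3})$ at a point of the half-size bidisc. As $f_1$ is a standard saddle, $|\fc_1(\tau)|\le\ee^{-\sigma N_1/4}$.

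\medskip\noindent\textbf{Step 3: from $\mathcal D$ to the origin.}
By \eqref{eq:C}, the function $u=\log(N_1^{Cp}/|\mathfrak C|)$ is superharmonic and non-negative outside $\mathcal K$. By Step 2, $u\ge cN_1$ on $\mathcal D$. The minimum principle gives $u\ge cN_1$ on the circle $|\tau|=\tau_1/2$, with a smaller $c$.

Compare $u$ with a multiple of $\log(\kappa_1|\tau|/2\vartheta)$ on the annulus $2\vartheta/\kappa_1\le|\tau|\le\tau_1/2$. Since $\vartheta\ge\ee^{-Cp}$, we get $u\ge cN_1/p$ on $|\tau|=4\vartheta/\kappa_1$. Inside this circle the geometry is fixed up to a dilation, so $u(0)\ge cN_1/p$. Thus
\[
|\tilde\Gamma|\le\exp(Cp\log N_1-cN_1/p).
\]
For large $K_1$ this contradicts Proposition \ref{prop:arith}. \qed

\section{Proof of Theorem \ref{thm:1}}\label{sec:9}

Fix $R$, and let $m=K+3$.

\subsection{Choice of the depths}

Remove from $[\tau_0/4,\tau_0/2]$ the exceptional discs, with their radii doubled. At most $CN^2$ intervals remain. On them let $\Lambda_k^*(\tau)$ be the value of $\Lambda_k$ at $(v(z_*,\e_*),\e_*,H(\tau))$. By Cauchy estimates, $\Lambda_k^*-D_k$ and its derivative are $O((1+n^2)p^C\omega)$.

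If $|k|>N$ and $|\Lambda^*_k|\le1$ somewhere, then $n^2\ge cN$. In that case \eqref{eq:Dk} shows that $|\partial_\tau\Lambda^*_k|\ge1$ on every interval. So the set where $|\Lambda_k^*|<|k|^{-K}$ for some $|k|>N$ has measure at most $CN^2\sum_{|k|>N}|k|^{-K}=o(\tau_0)$. We remove this set, and also $T_0$.

We are left with a measurable set $T$ of measure at least $\tau_0/10$. Fix $\tau\in T$ and $h=H(\tau)$. Then $|\fc|>\ee^{-\sqrt N}$, and item 4 of Proposition \ref{prop:inv} applies at the critical point.

\subsection{Small standing waves are close to the Stokes polynomial}

For a standing wave write $u=(\eta,\psi)$, and let $\e$ be the coefficient of $\cos x\cos t$ in $\eta$. If $\e\neq0$, define $v$ by \eqref{eq:v}. Given constants $C_1,C_2$, let $\mathcal Q$ be the set of points of $\Sigma_R(h)$ such that
\[
|g-\gamma|\le2C_1\tau_0,\qquad\|u\|_{L^2}\le C_2\sqrt{\tau_0}.
\]

\begin{lemma}\label{lem:apriori}
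Consider a point of $\mathcal Q$. If $|\e|\le\tau_0^{10}$, then $|u|_{m+3}\le\tau_0^9$. If $|\e|>\tau_0^{10}$, then $|v-v^M(\e,h)|_{m+3}\le\omega$.
\end{lemma}

\begin{proof}
For large $s$, interpolation gives $U:=|u|_{m+3}\le\tau_0^{0.49}$. The harmonics $|k|>J$ contribute to $U$ at most $CRJ^{m+6-s}\le\omega^2\tau_0^{20}$. Let $\bar u$ be the difference between $u$ and the mode \eqref{eq:mode}. Applying \eqref{eq:L0} to the harmonics $|k|\le J$ of \eqref{eq:ww}, we get
\[
|\bar u|_{m+3}\le CJ^6(U^2+\tau_0U)+\omega^2\tau_0^{20}\le p^{-0.09}U+\omega^2\tau_0^{20}.
\]
This proves the first assertion. In the second case it shows that $|v|_{m+3}\le Cp^{-0.09}$. Subtracting the equations for $v$ and $v^M$ and arguing in the same way, we find
\[
|v-v^M|_{m+3}\le CJ^6\big(p^{-0.09}|v-v^M|_{m+3}+|\e|^{M+1}\big)+\omega^2 .
\]
Since $J^6=p^{0.03}$, the second assertion follows.
\end{proof}

\subsection{A line free of solutions}

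\begin{lemma}\label{lem:line}
There is a real number $b$, with $p^{-C}\le|b|\le1$, such that no point of $\mathcal Q$ with $|\e-\sqrt\tau|\le d$ satisfies
\begin{equation}\label{eq:line}
\ell(v)-z_*=b\,(\e-\e_*).
\end{equation}
\end{lemma}

\begin{proof}
For complex $\e$ with $|\e-\sqrt\tau|\le d$, the change of variables in $\cA_0$ and $\cB_0$ is within $O(d)=o(1/p)$ of a real one. So any fixed number of derivatives of $\fe$, and the norm of $\ell$ on $L^2$, are bounded by $p^C$. Hence $\cF$ is holomorphic and bounded by $p^C$ in the norm $|\cdot|_m$, for such $\e$ and for $|v|_{m+3}\le1$, $|z|\le1$.

Differentiate the range equation once and twice at $(z_*,\e_*)$. Item 4 of Proposition \ref{prop:inv} bounds the first derivatives of $v(z,\e)$ by $p^C$ in $L^2$. They are also $O(\ee^{Cp})$ in the norm $\|\cdot\|_{0.9\sigma}$, so their harmonics beyond a constant multiple of $p$ are negligible. They are thus bounded by $p^C$ in $H^{10(m+5)}$. The same argument then applies to the second derivatives. In particular $|f_{zz}|\le p^C$ at the critical point.

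By \eqref{eq:hess} we can now choose $b=\pm p^{-C}$ so that
\[
\mathfrak q:=b f_{z\e}+\tfrac12b^2f_{zz}+\tfrac12f_{\e\e}
\]
has the sign of $\fc$ and satisfies $|\mathfrak q|\ge p^{-C}$.

Suppose that a standing wave $v$ satisfies \eqref{eq:line}. Put $z=\ell(v)$, so that $\cF(v;z,\e,h)=0$, and let $\xi=(z-z_*,\e-\e_*)$. By Lemma \ref{lem:apriori}, $|z|\le p^C\omega$. By \eqref{eq:line} it follows that $|\xi|\le p^C\omega$. Let $\tilde v(\xi)$ be the Taylor polynomial of degree two of $v(z,\e)$ at the critical point. Then
\begin{equation}\label{eq:jet}
|\cF(\tilde v;z,\e,h)|_m\le p^C|\xi|^3+\ee^{-\delta N/4},\qquad z-\ell(\tilde v)=\fc+\mathfrak q\,(\e-\e_*)^2+O(p^C|\xi|^3).
\end{equation}
Let $w=v-\tilde v$ and $X=\|w\|_{L^2}$. We have $X\le p^C\omega$ and $\|w\|_{H^{10(m+5)}}\le p^C$, whence $|w|_{m+3}\le p^CX^{9/10}$ by interpolation. Apply item 4 of Proposition \ref{prop:inv} to $w$, with $\cL$ taken at the critical point. This gives
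\[
X\le p^C\big(|\xi|X^{9/10}+X^{9/5}+|\xi|^3+\ee^{-\delta N/4}\big).
\]
The second term is absorbed by the left hand side. The first is at most $X/4+p^C|\xi|^{10}$. So $X\le p^C(|\xi|^3+\ee^{-\delta N/4})$.

Finally $z-\ell(\tilde v)=\ell(w)$. Since $\fc$ and $\mathfrak q$ have the same sign, \eqref{eq:jet} yields
\[
\ee^{-\sqrt N}+p^{-C}|\xi|^2\le p^C\big(|\xi|^3+\ee^{-\delta N/4}\big).
\]
This is impossible for $|\xi|\le p^C\omega$.
\end{proof}

\subsection{Conclusion of the proof}

Let $\chi$ be a continuous function with values in $[0,1]$, supported in $|\e-\sqrt\tau|\le d$ and equal to $1$ for $|\e-\sqrt\tau|\le d/2$. For points of $\mathcal Q$ with $\e\ge0$ set
\[
\Xi=\e-\e_*-\chi(\e)\,b^{-1}(\ell(v)-z_*).
\]
For $\e<0$, define $\Xi$ by first translating $x$ by $\pi$. The function $\Xi$ is continuous on $\mathcal Q$. By Lemma \ref{lem:apriori} it equals $|\e|-\e_*+O(p^C\omega)$, so it can vanish only where $\chi=1$. By Lemma \ref{lem:line} it never vanishes.

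Choose $g_-<\gamma<g_+$, with $C_1\tau_0\le|g_\pm-\gamma|\le2C_1\tau_0$, such that
\begin{equation}\label{eq:gpm}
|g_\pm\,j\tanh jh-n^2|\ge\tau_0^2|k|^{-3}\qquad\hbox{for all }k\neq0 .
\end{equation}
This is possible because \eqref{eq:gpm} excludes a set of measure $O(\tau_0^2)$. The set
\[
\mathcal V=\{(u,g)\in\mathcal Q:\ g_-\le g\le g_+,\ \Xi\le0\}
\]
is closed in $\Sigma_R(h)$, contains $O_h$ and has diameter $O(\sqrt{\tau_0})$. To see that it is open, we check that all the inequalities which define it are strict at each of its points. We already know that $\Xi<0$, and this implies $|\e|\le\sqrt{\tau_0}$.

If $|\e|>\tau_0^{10}$, Lemma \ref{lem:apriori} gives $|g-\gamma|\le C\tau_0$ and $\|u\|_{L^2}\le C\sqrt{\tau_0}$, with $C$ depending only on $h_*$. It is enough to take $C_1,C_2>C$.

If $|\e|\le\tau_0^{10}$, then $|u|_{m+3}\le\tau_0^9$, and we only have to exclude $g=g_\pm$. In that case \eqref{eq:ww}, \eqref{eq:gpm} and interpolation would give
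\[
|u|_0\le C\tau_0^{-2}|u|_7^2\le C\tau_0^{-2}R^{1/2}|u|_0^{3/2}.
\]
This forces $u=0$, whereas the only flat point of $\Sigma_R(h)$ is $O_h$. So $\mathcal V$ is open and closed.

For $R,r>0$, let $\mathfrak E_{R,r}$ be the set of depths for which $O_h$ has no open and closed neighbourhood of diameter less than $r$ in $\Sigma_R(h)$. For arbitrarily small $\tau_0$ we have found a measurable set $H(T)$ which is disjoint from $\mathfrak E_{R,r}$, has measure at least $c\tau_0$ and lies within $C\tau_0$ of $h_*$. Hence $\mathfrak E_{R,r}$ does not have outer density one at $h_*$. This holds for almost every $h_*$. By the Lebesgue density theorem, which is valid for the outer measure of an arbitrary set, $\mathfrak E_{R,r}$ has measure zero. Taking the union over integer values of $R$ and $1/r$ completes the proof. \qed

\section{Conclusions}\label{sec:10}

Theorem \ref{thm:1} shows that no refinement of the existence theory can produce a continuous branch of smooth standing waves at a typical depth. It does not say that solutions are missing for some amplitudes. Near the saddle the solutions of the bifurcation equation form a hyperbola, and its two arcs may well cover all nearby amplitudes. What fails is the possibility of passing continuously from one arc to the other.

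Three questions are left open. The first is to exhibit an explicit depth for which the conclusion holds, since the density argument gives none. The second is the case of infinite depth, where there is no parameter in which to continue the critical value. The third concerns the regularity. We have not tried to optimise $s$, and the bound in $C^s$ is what keeps the higher resonant harmonics small. Whether a continuum of rougher standing waves exists, for instance of class $C^1$, is not decided by our argument.

\end{document}
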